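\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ku}{\Bbbk}
\newcommand{\toba}{\mathcal B}
\newcommand{\Ss}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbf H}
\newcommand{\ot}{\otimes}
\newcommand{\rD}{\overline{\Delta}}
\newcommand{\HV}{\mathtt{HV}}
\newcommand{\ydg}{{}^{\ku G}_{\ku G}\mathcal{YD}}
\DeclareMathOperator{\id}{id}
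\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Pointed Hopf algebras over finite groups]{Pointed Hopf algebras over finite groups: generation in degree one and liftings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Andruskiewitsch--Schneider Conjecture: a finite-dimensional pointed Hopf algebra in characteristic zero is generated by its group-like and skew-primitive elements. We also show that every invariant functional on the relations of a finite-dimensional Nichols algebra over a finite group integrates to a Hopf $2$-cocycle. For solvable groups, and under a mild hypothesis for all groups, the resulting cocycle deformations exhaust the liftings.
\end{abstract}
\maketitle

\section{Introduction}

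Let $H$ be a finite-dimensional pointed Hopf algebra over an algebraically closed field $\ku$ of characteristic zero, with group of group-like elements $G$. The graded Hopf algebra attached to its coradical filtration is a bosonization $R\#\ku G$, and the Yetter--Drinfeld module $V=R_1$ is the \emph{infinitesimal braiding} of $H$. The Lifting Method of Andruskiewitsch and Schneider \cite{AS1,AS2} divides the classification of such $H$ into four problems.
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item Find the $V$ whose Nichols algebra $\toba(V)$ is finite-dimensional.
\item Find the defining relations of $\toba(V)$.
\item Decide whether $R=\toba(V)$.
\item Find the \emph{liftings}, that is, the $H$ with $\gr H\simeq\toba(V)\#\ku G$.
\end{enumerate}
They conjectured in \cite{AS1} that the answer to (c) is always positive.

For abelian $G$ these problems were solved by Heckenberger \cite{H}, Angiono \cite{An}, and Angiono and Garc\'ia Iglesias \cite{AnG}. For non-abelian $G$, problem (a) was solved for non-simple indecomposable braidings by Heckenberger and Vendramin \cite{HV1,HV2}, and for simple modules over solvable groups in \cite{AHV}. It is open for simple modules in general. Problems (c) and (d) have been treated one family at a time. Angiono and Sanmarco \cite{AnS} solved them for the braiding $\HV_1$. Angiono, Lentner and Sanmarco \cite{ALS} solved them for the types $\alpha,\gamma,\delta,\epsilon,\phi$, and Angiono and Guti\'errez \cite{AGu} for $\HV_3$ and $\HV_4$. See also \cite{GV} for some simple modules and \cite{AHV} for odd dimension. These results rest on explicit presentations, and several use a computer.

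We treat (c) and (d) without a complete answer to (a) or (b).

\begin{mainthm}\label{thm:A}
Every finite-dimensional pointed Hopf algebra over $\ku$ is generated by its group-like and skew-primitive elements.
\end{mainthm}

Let $M(V)$ be the module of minimal relations of $\toba(V)$. The \emph{components} of $V$ are its braid-indecomposable summands, see \S\ref{subsec:yd}. We write $G_U$ for the group generated by the support of $U$.

\begin{mainthm}\label{thm:B}
Let $G$ be a finite group and $V\in\ydg$ with $\dim\toba(V)<\infty$.
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item For every $G$-invariant functional $\lambda$ on $M(V)$, the Hopf algebra $\cL(\lambda)$ of \eqref{eq:L} is a lifting of $\toba(V)$ and a cocycle deformation of $\toba(V)\#\ku G$.
\item Every lifting is isomorphic to some $\cL(\lambda)$, provided that
\begin{equation}\tag{$*$}
\text{no simple component $U$ of $V$ with $G_U$ non-solvable embeds in $M(U)$.}
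\end{equation}
\end{enumerate}
In particular, a finite-dimensional pointed Hopf algebra with solvable group is a cocycle deformation of $\toba(V)\#\ku G$, where $V$ is its infinitesimal braiding.
\end{mainthm}

For $V=\HV_1$ this recovers the main theorem of \cite{AnS}. It also covers the remaining braidings of \cite{HV1,HV2}, namely $\HV_2$, $\Gamma_4$, $T$, $\beta_3'$ and $\beta_3''$, and all sums of commuting braidings that satisfy $(*)$. We have not been able to remove $(*)$, and we know of no $V$ that violates it. Theorem \ref{thm:A} and Theorem \ref{thm:B}(a) do not need it.

The new tools are two theorems on the relations of an arbitrary Nichols algebra over a finite group, proved in \S\ref{sec:relations}. They translate the hard Lefschetz theorem and pointwise purity through the equivalence of Kapranov and Schechtman \cite{KS} between graded bialgebras and perverse sheaves. In \S\ref{sec:rigid} we compare generators and relations for the classified braidings. In \S\ref{sec:pre} we add a primitive relation as a new generator, as in \cite{AS2,An}. The classification then leaves one case, an odd central relation of a simple module, which we exclude by playing the Lefschetz theorem against Radford's formula. In \S\ref{sec:liftings} we construct the cocycles. Obtaining them from functionals on a larger Hopf algebra goes back to Masuoka \cite{Ma}, and the proof that there are no obstructions is modelled on Ran's $T^1$-lifting argument \cite{Ra}. The role of $\Hom(M(V),V)$ comes from \cite{AKM}; see \cite{Me} for the link between rigidity and (c).

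\section{Preliminaries}

\subsection{Yetter--Drinfeld modules}\label{subsec:yd}
Our general reference is \cite{HS}. Let $G$ be a finite group. The category $\ydg$ is semisimple, with braiding $c(v\ot w)=g\cdot w\ot v$ and twist $\theta(v)=g\cdot v$ for $v\in V_g$. The twist is a scalar $\theta_X$ on each simple $X$. We say that $X$ and $Y$ \emph{commute} if $c^2=\id$ on $X\ot Y$. In that case their supports commute, and $\supp X$ acts by scalars on each homogeneous component of $Y$.

Decompose $V$ into simple summands over $G_V$, and join two of them when they do not commute. The sums $U_a$ over the connected components of this graph are the \emph{components} of $V$. By the previous remark, the simple summands of $U_a$ stay simple over $G_{U_a}$.

An object $W$ is \emph{odd} for $V$ if it has dimension one, commutes with $V$, and $\theta_W=-1$. If $G=G_V$, then a simple $W\subset V^{\ot n}$ that commutes with $V$ has dimension one, and $\theta_W=\pm1$. So such a $W$ is odd when $\dim\toba(W)<\infty$.

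\subsection{Nichols algebras}
Let $V$ be finite-dimensional. Write $T=T(V)$ and $\toba=\toba(V)=T/J$, and view $\toba$ inside the shuffle Hopf algebra $T^c=T^c(V)$. Subscripts denote degrees, and $\rD$ is the reduced coproduct. Put
\[
M=M(V)=J/(VJ+JV),\qquad E^{(n)}=T/\langle J_k:k<n\rangle .
\]
The Hopf algebra $E^{(n)}$ agrees with $\toba$ in degrees $<n$. In degree $n$ the kernel of $E^{(n)}\to\toba$ is $M_n$, and it consists of primitive elements. Since $\toba(V)$ is the braided tensor product of the $\toba(U_a)$, we have over $G_V$
\begin{equation}\label{eq:M-sum}
M(V)\simeq\bigoplus_aM(U_a)\oplus\bigoplus_{a<b}U_a\ot U_b .
\end{equation}

Let $\Ss$ be the antipode of a braided Hopf algebra $R$. The square of the antipode of $R\#\ku G$ restricts to the automorphism $\varsigma=\theta^{-1}\Ss^2$ of $R$. On $T_n$ and $T^c_n$, the map $\Ss^2$ is the full twist braid. The braid group acts on $V^{\ot n}$ through a finite group, so $\Ss^2$ has finite order there. Also $\Ss^2=\id$ on $M$.

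If $V=V_1\oplus\dots\oplus V_r$ with $V_i$ simple, then $T$ and $M$ are $\Z^r$-graded. Let $\vartheta$ be the character of $\Z^r$ with $\vartheta(\alpha_i)=\theta_{V_i}$. Then $\varsigma=\vartheta(\beta)^{-1}$ in degree $\beta$, whence
\begin{equation}\label{eq:twist}
\theta=\vartheta(\beta)\quad\text{on }M_\beta .
\end{equation}

\subsection{Cocycle deformations}
A $2$-cocycle $\sigma$ on a Hopf algebra $A$ gives a Hopf algebra $A^\sigma$ with the same coproduct and with product
\[
a\cdot_\sigma b=\sigma(a_{(1)},b_{(1)})\,a_{(2)}b_{(2)}\,\sigma^{-1}(a_{(3)},b_{(3)}).
\]
Its antipode is $\Ss_\sigma=Q*\Ss*Q^{-1}$, where $Q(a)=\sigma(a_{(1)},\Ss a_{(2)})$, see \cite{Do}. If $Q\circ\Ss=Q$, then $\Ss_\sigma^2=\Ss^2$. These formulas hold over any commutative base ring.

\section{The relations of a Nichols algebra}\label{sec:relations}

In this section $V\in\ydg$ is finite-dimensional, but $\toba(V)$ need not be.

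\subsection{Statements}
Fix $n\ge2$ and put $E=E^{(n)}$ and
\[
C_n=\{y\in T^c_n:\rD y\in\toba\ot\toba\}.
\]
For $y\in C_n$ we view $\rD y$ in $E\ot E$ and set
\[
u(y)=m(\Ss\ot\id)\rD y\in E_n,\qquad \kappa(y)=u(y)-\Ss u(y).
\]
Suppose that $E$ maps to a connected Hopf algebra containing an element $a$ with $\rD a=\rD y$. Then $\Ss a=-a-u(y)$, so
\begin{equation}\label{eq:kappa}
\Ss^2a=a+\kappa(y).
\end{equation}
In particular $\Ss^2$ acts trivially on $C_n/\toba_n$. We choose a $\Z^r$-graded complement $Y_n$ of $\toba_n$ in $C_n$, in $\ydg$, that is fixed pointwise by $\Ss^2$. Then $\kappa(Y_n)\subset M_n$ by \eqref{eq:kappa}.

\begin{theorem}\label{thm:lef}
The map $\kappa\colon Y_n\to M_n$ is an isomorphism in $\ydg$.
\end{theorem}

\begin{cor}\label{cor:lef}
Let $A$ be a connected graded Hopf algebra in $\ydg$ that contains $E^{(n)}$, and suppose that $\Ss^2$ is semisimple on $A_n$. If $a\in A_n$ and $\rD a\in E^{(n)}\ot E^{(n)}$, then $\rD a\in\rD(E^{(n)}_n)$.
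\end{cor}

\begin{proof}
Since $T^c$ is cofree, $\rD a=\rD b+\rD y$ with $b\in E_n$ and $y\in Y_n$. Now $\Ss^2(a-b)=a-b+\kappa(y)$, and $\Ss^2$ fixes $\kappa(y)$. So $\kappa(y)=0$, and $y=0$.
\end{proof}

For a composition $\nu$ of $n$, let $\Delta_\nu$ be the corresponding component of the iterated coproduct. Let $p\colon J\to M$ be the projection. If $\nu=(1^a,k,1^b)$, then $\Delta_\nu(J_n)\subset V^{\ot a}\ot J_k\ot V^{\ot b}$, and we put $p_\nu=\id\ot p\ot\id$. Summing over these $\nu$, we get
\[
\Phi=\sum_\nu p_\nu\Delta_\nu\colon J\longrightarrow T^c(V\oplus M).
\]
This is a map of bicomodules over $\toba$. It is also a map of bimodules, because $p$ kills $VJ+JV$.

\begin{theorem}\label{thm:pure}
There is a $\Z^r$-graded complement $M'\in\ydg$ of $VJ+JV$ in $J$ on which $\Phi=p$. Hence $\Phi(J)=\toba M\toba$, which is the part of $\toba(V\oplus M)$ of degree one in $M$.
\end{theorem}

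\subsection{Perverse sheaves}
As $V$ is defined over $\overline{\mathbb Q}$, we may assume $\ku=\C$.

Let $\mathfrak B_n$ be the category of \cite{KS}. Its objects are the compositions $\nu$ of $n$. Its morphisms are the universal operations between the spaces $A_\nu=A_{\nu_1}\ot\dots\ot A_{\nu_k}$, where $A$ is a connected graded bialgebra in a braided category. By the bialgebra axiom, every morphism is a linear combination of composites of comultiplications, a braid, and multiplications, applied in this order. A \emph{module} is a linear functor from $\mathfrak B_n$ to vector spaces of any dimension. Each $A$ gives a module $[A]$.

By \cite[Theorem 1.3]{KS}, modules are equivalent to perverse sheaves on $\Sym^n\C$ that are constructible for the stratification by multiplicities. The value at $\nu$ is a hyperbolic stalk at a point of the stratum of type $\nu$. Thus a sheaf vanishes on an open union of strata if and only if the module vanishes at the corresponding $\nu$. The value at $(1^n)$, with its braid group action, is the local system on the open stratum, up to the sign character.

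Let $L$ be the local system given by $V^{\ot n}$; it has finite monodromy. Universal properties identify three modules.
\begin{itemize}[leftmargin=*]
\item $[T]$ is freely generated by its value at $(1^n)$. So it is the extension by zero of $L[n]$.
\item $[\toba]$ has no nonzero submodule or quotient that vanishes at $(1^n)$. So it is the intermediate extension $\operatorname{IC}(L)$.
\item $E_n$ is the quotient of $\bigoplus_{0<a<n}\toba_a\ot\toba_{n-a}$ by associativity. Hence $[E]$ is initial among the modules that agree with $[\toba]$ away from $(n)$. So $[E]={}^p\!j_!j^*[\toba]$, where $j$ is the inclusion of the complement of the small diagonal.
\end{itemize}

The group $\C^\times$ acts on $\Sym^n\C$ by scaling. Its monodromy is a natural automorphism $\tau$ of our sheaves, and a perverse sheaf is equivariant if and only if $\tau=\id$ on it \cite{Ve}. We orient $\C^\times$ so that $\tau$ is the full twist on the open stratum.

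\begin{lemma}\label{lem:tau}
On the value of any module at $(n)$ we have $\tau=\Ss^2$.
\end{lemma}

\begin{proof}
By Yoneda's lemma, $\tau$ is given by an endomorphism of the object $(n)$. So is $\Ss$, by its recursive definition. Write
\[
z=\tau-\Ss^2=\sum_\nu m\circ a_\nu\circ\Delta_\nu,
\]
where $a_\nu$ is a linear combination of braids whose number of strands is the length of $\nu$. For any braided vector space $U$, both $\tau$ and $\Ss^2$ act on $T(U)_n$ as the full twist. So $z$ kills $T(U)_n$.

Suppose that some $a_\nu\ne0$, and let $k$ be the least length of such a $\nu$. Among these $\nu$ of length $k$ and the braids $b$ occurring in $a_\nu$, choose a pair for which the exponent sum of $b$ is least. Let $U$ be the group algebra of the free group on $g_1,\dots,g_k$, as a Yetter--Drinfeld module under conjugation. Let $x\in U$ be the basis vector given by the identity element.

The elements $(\ad x)^s(g)$, for $g\neq1$ and $s\geq0$, are primitive in $T(U)$ and generate a free subalgebra. Put $u_i=(\ad x)^{\nu_i-1}(g_i)$. By Artin's theorem, distinct braids send $u_1\ot\dots\ot u_k$ to distinct words in these generators. Now $\Delta_{\nu'}(u_1\cdots u_k)$ is zero if $\nu'$ has length $>k$. If $\nu'$ has length $k$, it is the sum of the positive permutation braids that carry $\nu$ to $\nu'$, applied to $u_1\ot\dots\ot u_k$. By the choice of $b$, the word $b(u_1\ot\dots\ot u_k)$ has a nonzero coefficient in $z(u_1\cdots u_k)$. This is a contradiction.
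\end{proof}

\subsection{Proof of Theorem \ref{thm:lef}}
The space $C_n$ is the annihilator of the decomposable relations of $\toba(V^*)$, so $\dim Y_n(V)=\dim M_n(V^*)$. Hence it suffices to prove injectivity for all $V$.

Suppose that $0\neq y\in Y_n$ and $\kappa(y)=0$. Adjoin $Y_n$ freely to $E$, with the coproduct it has in $T^c$. The resulting module has a submodule with value $E_n\oplus\ku y$ at $(n)$ and $\toba_\nu$ elsewhere. By \eqref{eq:kappa} and Lemma \ref{lem:tau}, $\tau$ fixes $y$, so it has finite order on this submodule. Pass to $\tau$-invariants, and let $\cF=[\toba]^\tau$.

Restrict to the transversal slice $X\simeq\C^{n-1}$ of divisors with sum zero. Let $i$ be the inclusion of the origin, and $\delta$ the skyscraper sheaf there. We obtain an equivariant extension of $\delta$ by ${}^p\!j_!j^*\cF$. Its pushout to $\cF$ does not split, since $\rD$ is injective on $\toba_n\oplus\ku y$.

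Write $H_\times$ for equivariant cohomology, with $H_\times(\mathrm{pt})=\C[u]$. Put $K=i^*\cF$. The kernel of ${}^p\!j_!j^*\cF\to\cF$ is $\delta\ot H^{-1}(K)$. So the pushout is a nonzero class $\xi\in H^1_\times(i^!\cF)$ that dies under
\begin{equation}\label{eq:conn}
H^1_\times(i^!\cF)\to H^1_\times(K)\to H^1_\times\big(H^{-1}(K)[1]\big)=u\,H^{-1}(K).
\end{equation}
We show that \eqref{eq:conn} is injective.

Put $\bH^k=H_\times^{k-1}(X\setminus0,\cF)$. This is the intersection cohomology of a weighted projective space with coefficients in a local system of finite monodromy, centred at degree $0$. The class $u$ acts as a nonzero multiple of an ample class. By the hard Lefschetz theorem \cite{BBD}, $u^k\colon\bH^{-k}\to\bH^k$ is bijective for $k\ge0$. There is an exact sequence
\[
H^k_\times(i^!\cF)\to H^k_\times(K)\to\bH^{k+1}\to H^{k+1}_\times(i^!\cF).
\]
The complex $K$ lies in degrees $\le-1$, and $i^!\cF$ in degrees $\ge1$. Hence $H^k_\times(K)\simeq\bH^{k+1}$ for $k\le-1$.

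Let $\xi'\in H^1_\times(K)$ be the image of $\xi$. Since $H^1(K)=0$, the Gysin sequence gives $\xi'=u\xi''$. As $\xi$ dies under \eqref{eq:conn}, $\xi''$ vanishes in $H^{-1}(K)$. So $\xi'=u^2\xi'''$ with $\xi'''\in H^{-3}_\times(K)=\bH^{-2}$. But $\xi'$ vanishes in $\bH^2$, hence $\xi'''=0$ and $\xi'=0$. Thus $\xi$ comes from $\bH^1$. Finally, $\bH^1=u\bH^{-1}$ lies in the image of $H^0_\times(K)$. So $\xi=0$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:pure}}
We use mixed Hodge modules \cite{Sa}, with $L$ of weight $0$. The sheaf $[\toba]$ is pure of weight $n$, and $\cQ=\ker([T]\to[\toba])$ has weights $\le n-1$.

For $2\le k<n$, let $\cQ_k\subset\cQ$ be the largest submodule that is killed by all $p_\nu$ with $\nu=(1^a,k,1^b)$. Let $i\colon Z\to\Sym^n\C$ be the stratum of this type. Suppose that all parts of $\nu'$ are $<k$. Then any morphism $\nu'\to\nu$ creates the part $k$ by a multiplication, so the image of $\cQ(\nu')$ is killed by $p_\nu$. Hence $\cQ/\cQ_k$ is supported on $\overline Z$. By maximality, it has no nonzero subobject supported on $\overline Z\setminus Z$.

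Away from $\overline Z\setminus Z$, the sheaf $\cQ/\cQ_k$ is therefore a quotient of
\[
i_*\,{}^p\!H^0(i^*\cQ)=i_*\,{}^p\!H^{-1}(i^*[\toba]).
\]
A transversal slice to $Z$ carries a contracting $\C^\times$-action. So $i^*[\toba]$ is pure of weight $n$, by the argument of \cite{Sp}, and the displayed sheaf is pure of weight $n-1$. It follows that the image of $W_{n-2}\cQ$ in $\cQ/\cQ_k$ is supported on $\overline Z\setminus Z$. This image is then zero.

Put $\cQ'=\bigcap_k\cQ_k$. We have shown that $\cQ/\cQ'$ is a quotient of $\gr^W_{n-1}\cQ$, so it is semisimple. It has no subobject supported on the small diagonal, and hence no such quotient. Therefore its value at $(n)$ is spanned by products:
\[
J_n=\cQ'((n))+(VJ+JV)_n .
\]
Since $\Phi=p$ on $\cQ'((n))$, the graded submodule $\{r\in J_n:\Phi(r)=p(r)\}$ maps onto $M_n$. We take for $M'_n$ a section of this map. The last claim follows because $M'$ generates $J$. \qed

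\section{Generators versus relations}\label{sec:rigid}

\subsection{The classified braidings}
Let $U=V_1\oplus\dots\oplus V_r$ have a single component, with $V_i$ simple, $G=G_U$ and $\dim\toba(U)<\infty$. If $r\ge2$ and $G$ is not abelian, then by \cite[Theorem 2.1]{HV1} and \cite[Theorem 2.5]{HV2}, $U$ belongs to one of three classes.
\begin{enumerate}[leftmargin=*,label=\rm(\Roman*)]
\item The types $\alpha_r,\gamma_r,\delta_r,\epsilon_r,\phi_4$.
\item The pairs $\HV_1$ and $\HV_2$ over $\Gamma_3$, with Nichols algebras of dimension $10368$; the pair over $\Gamma_4$; the pair over $T$; and the triples $\beta_3'$, $\beta_3''$.
\item The pairs $\HV_3$ and $\HV_4$ over $\Gamma_3$, with Nichols algebras of dimension $2304$.
\end{enumerate}
In every case, either $\theta_{V_i}=-1$, or $\dim V_i=1$ and $\theta_{V_i}$ has order $6$.

\begin{pro}\label{pro:conn}
Let $U$ be as above, with $r\ge2$ or $G$ abelian. Then $M(U)$ contains no summand of $U$, and no object that is odd for $U$.
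\end{pro}

\begin{proof}
For a finite-dimensional Nichols algebra of diagonal type, no defining relation has the degree and the character of a generator \cite[\S6]{AKM}. If $G$ is abelian, we apply this to $U$, and to $U\oplus W$ with $W$ odd.

\smallskip\noindent\emph{Class} (I). By \cite[\S3]{ALS}, $U$ is twist-equivalent to a diagonal braiding of simply laced Cartan type with all labels $-1$. The relations of the latter are $x_\alpha^2$, $[x_{ijk},x_j]_c$ and $x_{ij}$ \cite[\S2.1]{ALS}, and they have even degree. So $\theta=1$ on $M(U)$ by \eqref{eq:twist}, and both claims follow.

\smallskip\noindent\emph{A bound on $M(U)$.} By \cite[\S14.1]{HS}, the positive roots $\gamma$ can be ordered, and simple subobjects $V_\gamma\subset\toba(U)$ chosen, with two properties. First, $\toba(U)$ is the ordered product of the $\toba(V_\gamma)$. Second, for $\gamma<\gamma'$ the commutator $[V_\gamma,V_{\gamma'}]_c$ lies in the product of the factors strictly between $\gamma$ and $\gamma'$. These commutation rules and the relations of the $\toba(V_\gamma)$ suffice to reduce any word to ordered form. Hence there is a graded surjection
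\begin{equation}\label{eq:pbw}
\bigoplus_\gamma M(V_\gamma)\oplus\bigoplus_{\gamma<\gamma'}V_\gamma\ot V_{\gamma'}\longrightarrow M(U).
\end{equation}

Each $V_\gamma$ is a summand of a reflection of $U$, and reflections belong to the same list. In classes (II) and (III), $V_\gamma$ is one of the following: a point; a diagonal plane with both labels $-1$; the module with Nichols algebra $\mathtt{FK}_3$; the tetrahedral module whose Nichols algebra has dimension $72$; or a braiding of type $\alpha_2$. A point has the single relation $x^N$, where $N$ is the order of its twist. The other modules have twist $-1$ and relations of even degree \cite{AG,ALS}. So $\theta=1$ on $M(V_\gamma)$, and only the terms $V_\gamma\ot V_{\gamma'}$ concern us.

An odd object in $V_\gamma\ot V_{\gamma'}$ would force $\theta_{V_{\gamma'}}=-\theta_{V_\gamma}$. This is impossible, as these twists have order $2$ or $6$.

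Suppose now that $V_j$ embeds in $M_\beta$. Then $\beta=\gamma+\gamma'$; put $\delta=\beta-\alpha_j\ne0$. For a one-dimensional $X\in\ydg$, let $m_X$ be the character of $\Z^r$ whose value on $\alpha_i$ is the scalar by which $c^2$ acts on $X\ot V_i$. Then
\begin{equation}\label{eq:delta}
\vartheta(\delta)=1,\qquad m_X(\delta)=1 .
\end{equation}
We use the following objects $X$.
\begin{itemize}[leftmargin=*]
\item The summands $V_i$ of dimension one.
\item The sign character $\sgn$ of $G/Z(G)\simeq\mathbb S_3$, in the cases related to $\Gamma_3$.
\item An object $X_i\subset V_i\ot V_i$. If $V_i$ is induced from a character $\sigma$ of the centralizer of $g$ and has dimension $\ge3$, then $X_i$ has degree $g^2$ and a character extending $\sigma^2$. If $V_i$ has dimension $2$ and diagonal basis $x,\ y=g\cdot x$, with $g$ in the support of the larger summand, then $X_i$ is spanned by $x\ot y+y\ot x$.
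\end{itemize}

\smallskip\noindent\emph{Class} (II). In rank two we take $V_1$ to be the larger summand. In rank three we number the summands as in \cite{HV2}, so that $\dim V_3=3$. The conditions defining these modules give the values below on the simple roots. Here $q,\omega,\iota$ are roots of unity of orders $6,3,4$.
\[
\begin{array}{l|l|c}
U&\text{characters}&N\\ \hline
\HV_1,\ T&\vartheta=(-1,q),\quad m_{V_2}=(q^{-1},q^2)&6\\[2pt]
\HV_2&\vartheta=(-1,-1),\quad m_{\sgn}=(-1,1),&6\\
&m_{X_1}=(1,\omega),\quad m_{X_2}=(\omega,\omega)&\\[2pt]
\Gamma_4&m_{X_1}=(1,\pm\iota),\quad m_{X_2}=(\iota,-1)&4\\[2pt]
\beta_3'&m_{V_1}=(q^2,q^{-1},1),\quad m_{V_2}=(q^{-1},q^2,q^{-1}),&6\\
&m_{\sgn}=(1,1,-1),\quad m_{X_3}=(1,q^{-2},1)&\\[2pt]
\beta_3''&m_{V_1}=(q^2,q^{-1},1),\quad\vartheta=(q,-1,-1),&6\\
&m_{\sgn}=(1,1,-1),\quad m_{X_2}=(q^{-2},\omega,\omega)&
\end{array}
\]
In each row, \eqref{eq:delta} gives $\delta\in N\Z^r$. All coordinates of $\delta$ are $\geq-1$.

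For the root system $B_2$ the coordinates of $\delta$ are $\le3$, so $\delta=0$. For $G_2$, which is the case $T$, the only candidate with a coordinate $6$ is $(6,2)$; so again $\delta=0$. In rank three, the coordinates of a root are bounded by $(2,3,4)$, and the roots without $\alpha_1$ form a system $B_2$ in which $\alpha_2$ has coefficient $\le1$. So $\delta_1=0$, and one of $\gamma,\gamma'$ lies in this $B_2$. Then $\delta_2\le4$, so $\delta_2=0$, and one of $\gamma,\gamma'$ is $\alpha_1$ or $\alpha_3$. Then $\delta_3\le5$, so $\delta=0$. In all cases we reach a contradiction.

\smallskip\noindent\emph{Class} (III). We use the description in \cite[\S\S2.6--2.7]{AGu}. The ordered roots are $\alpha_1,\ 2\alpha_1+\alpha_2,\ \alpha_1+\alpha_2,\ \alpha_2$, and $V_{k\alpha_1+\alpha_2}=(\ad_cV_1)^kV_2$. From $\vartheta$ and $\sgn$ we get $\delta\in2\Z^2$. So the pair of roots is $\{\gamma,\gamma+\alpha_j\}$ and $\delta=2\gamma$, where
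\[
(\gamma,j)\in\{(\alpha_1,2),\ (\alpha_2,1),\ (\alpha_1+\alpha_2,1)\}.
\]
In each case $V_{\gamma+\alpha_j}$ is the commutator of $V_\gamma$ and $V_j$.

Define $X\subset V_\gamma\ot V_\gamma$ in the same way as $X_i$. It is spanned by a tensor $\sum x'\ot x''$ on which $c=-1$, and one checks that $m_X(\alpha_1)=1$. As $V_j$ occurs in degree $\alpha_j+2\gamma$, the object $X$ has $G$-degree $1$ and $Z(G)$ acts trivially on it. So $X$ is trivial or $\sgn$, and $m_X(\alpha_1)=1$ shows that it is trivial. The tensor products of modules of dimensions $3$ and $2$, or $3$ and $3$, that occur here are multiplicity free, as they are for $\mathbb S_3$. Hence the only copy of $V_j$ in the product of $V_\gamma$ and $V_{\gamma+\alpha_j}$ is the image of $X\ot V_j$.

Let $n$ be the height of $\beta$. In $E^{(n)}$ we have $\sum x'x''=0$. Expanding the commutators and using $c=-1$ on $X$, we get in $E^{(n)}$
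\[
\sum[x',[x'',v]_c]_c=0=\sum[[v,x']_c,x'']_c,\qquad v\in V_j .
\]
Therefore \eqref{eq:pbw} kills this copy of $V_j$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:solv}
Let $U$ be simple over $G_U$, with $G_U$ solvable and $\dim\toba(U)<\infty$. Then $U$ does not embed in $M(U)$.
\end{lemma}

\begin{proof}
We may assume that $G_U$ is not abelian. By \cite[Theorem 1.2]{AHV}, $U$ is one of the known modules attached to an affine rack with $3$, $4$, $5$ or $7$ elements, or to a conjugacy class of $\mathbb S_4$. Their relations are given in \cite{MS,AG,HLV,GV}. Either $\theta_U=-1$ and the relations have even degree, or $\theta_U$ has order $3$ and they have degrees $2$, $3$, $6$. So $\theta_U^n\neq\theta_U$ whenever $M_n\ne0$, and \eqref{eq:twist} applies.
\end{proof}

\subsection{Several components}

\begin{lemma}\label{lem:link}
Let $\dim\toba(U)<\infty$ and $G=G_U$. If $U_a$ and $U_b$ are different components, then $\Hom(U_a\ot U_b,U)=0$.
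\end{lemma}

\begin{proof}
Suppose that a simple $W\subset U_c$ embeds in $V_i\ot V_j$, where $V_i\subset U_a$ and $V_j\subset U_b$ are simple. We may assume that $c\ne a$. Then $W$ and $V_j$ commute with $U_a$, and hence so does $V_i\subset W\ot V_j^*$. So $U_a=V_i$ is odd, and $\theta_W=-\theta_{V_j}$.

If $c\neq b$, then $V_j$ is odd too. Then $W$ is a point with twist $1$, which is impossible. So $c=b$. If $G_{U_b}$ is abelian, we contradict \cite[\S6]{AKM} for $U_a\oplus U_b$. Otherwise $U_b$ is simple or belongs to (I)--(III), and it has no two summands with opposite twists.
\end{proof}

\section{Pre-Nichols algebras}\label{sec:pre}

\subsection{Odd central extensions}

\begin{pro}\label{pro:odd}
Let $V\in\ydg$ be simple and $n\ge2$. There is no finite-dimensional pre-Nichols algebra $R$ of $V$ with an element $w\in R_n$ such that
\begin{enumerate}[leftmargin=*,label=\rm(\roman*)]
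\item $\ku w$ is odd for $V$, and the space of primitive elements of $R$ is $V\oplus\ku w$;
\item $R/\langle w\rangle=\toba(V)$.
\end{enumerate}
\end{pro}

\begin{proof}
Suppose that $R$ exists. The $G$-degree of $w$ is central, so it acts on $V$ by a scalar $\zeta$, and $\zeta^n=-1$. If $f$ has degree $n$ and spans a copy of $\ku w$, write $[f,a]=fa-\zeta^{|a|}af$. A \emph{skew derivation} will mean a map with $d(ab)=d(a)b+\zeta^{|a|}a\,d(b)$. We put
\[
d^\ot(a\ot b)=d(a)\ot b+\zeta^{|a|}a\ot d(b).
\]
Thus $[f\ot1+1\ot f,-]=[f,-]^\ot$ in the braided tensor square.

For $x\in V$, the element $[w,x]$ is primitive of degree $n+1$, so it is zero. Hence $[w,R]=0$ and $w^2=0$, and $wR$ is the kernel of $\pi\colon R\to\toba$.

The map $E^{(n)}\to R$ sends $M_n$ onto $\ku w$. By Theorem \ref{thm:lef} there is $\hat f\in Y_n$, spanning a copy of $\ku w$, such that $\kappa(\hat f)$ maps to $w$. Put $\varphi=\rD\hat f$. Its factors have degree $<n$, so we may view it in $R\ot R$.

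\smallskip\noindent\emph{Step 1. We have $[\hat f,\toba]\subset\toba$ in $T^c$.}
Let $A$ be obtained by freely adjoining to $E^{(n+1)}$ an element $f$ with $\rD f=\varphi$. Since $A_n$ embeds in $T^c_n$, we have $\Ss^2f=f$. So the automorphism $\varsigma$ has finite order on the generators of $A$, and $\Ss^2$ is semisimple on $A$. For $x\in V$ we have $\rD[f,x]=[\varphi,\Delta x]$. By Corollary \ref{cor:lef}, this lies in $\rD(E^{(n+1)}_{n+1})$. As $\rD$ is injective on $T^c_{n+1}$, we get $[\hat f,x]\in\toba$.

\smallskip\noindent\emph{Step 2. There is a skew derivation $d$ of $R$, of degree $n$, with}
\begin{equation}\label{eq:d}
\Delta d=d^\ot\Delta+[\varphi,\Delta(-)] .
\end{equation}
Lift $[\hat f,-]|_V$ to a morphism $\ku w\ot V\to R_{n+1}$ in $\ydg$. Extend it to a skew derivation $d\colon T\to R$ along the projection $T\to R$. The difference of the two sides of \eqref{eq:d} is then a skew derivation $T\to R\ot R$, and it vanishes in $\toba\ot\toba$. By Schur's lemma it sends $x\in V$ to $s\,w\ot x+s'\,x\ot w$, with scalars $s,s'$. Adding a multiple of $xw$ to $d(x)$, we may assume $s'=0$.

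Let $\mathsf N$ be the degree operator. Since skew derivations that agree on $V$ are equal,
\begin{equation}\label{eq:d2}
\Delta d(a)=d^\ot\Delta(a)+[\varphi,\Delta a]+s\,(w\ot1)(\id\ot\mathsf N)\Delta a,\qquad a\in T .
\end{equation}
Here all tensor factors are projected to $R$. Let $a\in\ker(T\to R)$ be homogeneous, and suppose that $d$ kills this kernel in lower degrees. By \eqref{eq:d2}, $d(a)$ is primitive of degree $>n$, so it is zero. By induction, $d$ descends to $R$.

Now take $a=w$. Since $[\varphi,\Delta w]=0$, we obtain
\[
\rD\,d(w)=sn\,w\ot w .
\]
So $\pi d(w)$ is primitive of degree $2n$, and hence zero. Write $d(w)=wb$ with $b\in R_n$. The component of $(\id\ot\pi)\Delta(wb)$ in $R_n\ot\toba_n$ is $w\ot\pi(b)$, and it must vanish. So $b\in\ku w$ and $d(w)=0$. Thus $sn=0$, and $s=0$.

\smallskip\noindent\emph{Step 3. The contradiction.}
Let $\ku[\eta]$ be the ring of dual numbers, with $\eta$ of degree $0$. Consider the Ore extension of $R[\eta]$ by a variable $f$, spanning a copy of $\ku w$, with $[f,a]=\eta\,d(a)$. Since $\zeta^n=-1$ and $\eta^2=0$, we have $f^2a=\zeta^{2|a|}af^2$. So the quotient $\widetilde R$ by $f^2$ equals $R[\eta]\oplus R[\eta]f$. Put
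\[
\Delta f=f\ot1+1\ot f+\eta\varphi .
\]
This respects the commutation rule by \eqref{eq:d}. It respects $f^2=0$, because
\[
(\Delta f)^2=\eta\,[f\ot1+1\ot f,\varphi]=\eta^2d^\ot\varphi=0 .
\]
It is coassociative because $\varphi=\rD\hat f$. So $\widetilde R$ is a connected graded braided Hopf algebra, free of finite rank over $\ku[\eta]$. The computation giving \eqref{eq:kappa} yields $\Ss^2f=f+\eta w$, while $\Ss^2w=w$. Hence $\Ss^2$ has infinite order.

On the other hand, Radford's formula for the fourth power of the antipode holds over $\ku[\eta]$, see \cite{KaS}. The integrals of $\widetilde R\#\ku G$ and of its dual are homogeneous. So the distinguished group-like element lies in $G$, and the modular function comes from a character of $G$. Both have finite order. Hence $\varsigma$ has finite order, and so does $\Ss^2=\theta\varsigma$. This is a contradiction.
\end{proof}

\subsection{Generation in degree one}

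\begin{theorem}\label{thm:pre}
Every finite-dimensional pre-Nichols algebra over a finite group is a Nichols algebra.
\end{theorem}

\begin{proof}
Let $R$ be a counterexample of least dimension, over all finite groups. Put $V=R_1$. We may assume $G=G_V$. Let $n$ be the least degree in which $R\to\toba(V)$ has a kernel, and let $W$ be a simple submodule of the kernel in that degree. Then $W$ consists of primitive elements and is a quotient of $M_n(V)$. So $U=V\oplus W$ has a finite-dimensional Nichols algebra, by \cite[Lemma 5.4]{AS2}.

Let $U_a$ be the components of $U$. By \eqref{eq:M-sum} and Lemma \ref{lem:link}, the map $M_n(V)\to W$ is nonzero on $M_n(U_a\cap V)$ for some $a$. The subalgebra generated by $U_a\cap V$ is again a counterexample. So $V\subset U_a$ by minimality.

If $W\subset U_a$, then $U$ has a single component, is not simple, and $W$ embeds in $M(V)\subset M(U)$. This contradicts Proposition \ref{pro:conn}. So $V=U_a$ and $W$ commutes with $V$; hence $W$ is odd for $V$. By Proposition \ref{pro:conn} again, $V$ is simple.

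By minimality, $R/\langle W\rangle=\toba(V)$. Also $R$ has no nonzero primitive elements of degree $>n$, since dividing by them would give a smaller counterexample. This contradicts Proposition \ref{pro:odd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $\gr H=R\#\ku G$. By \cite[Lemma 5.5]{AS1}, $R^*$ is a finite-dimensional pre-Nichols algebra. It is a Nichols algebra by Theorem \ref{thm:pre}, and hence so is $R$. Thus $\gr H$ is generated in degrees $\le1$, and $H$ is generated by the first term of its coradical filtration.
\end{proof}

\section{Liftings}\label{sec:liftings}

Assume that $\dim\toba(V)<\infty$. Put $\cT=T\#\ku G$, $I=J\#\ku G$ and $\cH=\cT/I$. Take $M'$ as in Theorem \ref{thm:pure}, and identify it with $M$. Fix a $\Z^r$-graded decomposition in $\ydg$
\[
T=\ku\oplus B'\oplus M'\oplus(VJ+JV).
\]

\subsection{Admissible functionals}
Let $S$ be a commutative algebra. The linear maps $F\colon\cT\to S$ with $F(1)=1$ and $F(gag')=F(a)$ for $g,g'\in G$ form a group under convolution. For such an $F$, put
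\[
\sigma_F(a,b)=F(a_{(1)})F(b_{(1)})F^{-1}(a_{(2)}b_{(2)}),\qquad \alpha_F=F*\id*F^{-1}.
\]
Then $\sigma_F$ is a $2$-cocycle, and $\alpha_F\colon\cT^{\sigma_F}\to\cT$ is an isomorphism of Hopf algebras over $S$. We call $F$ \emph{admissible} if
\[
F(B')=0\qquad\text{and}\qquad\sigma_F(I\ot\cT+\cT\ot I)=0 .
\]
In that case $\sigma_F$ descends to $\cH$.

For homogeneous $a\in J$ and $x\in V$, the equations $\sigma_F(a,x)=0=\sigma_F(x,a)$ express $F(ax)$ and $F(xa)$ as polynomials in values of $F$ in lower degrees. So an admissible $F$ is determined recursively by $F|_{M'}$, which is $G$-invariant.

Let $\cO$ be the commutative algebra that represents admissible functionals. It is graded and connected, and it is a quotient of the symmetric algebra $\Sym(M_G)$ on the $G$-coinvariants of $M$.

\begin{theorem}\label{thm:smooth}
We have $\cO=\Sym(M_G)$. That is, every $\lambda\in\Hom_G(M,\ku)$ extends to a unique admissible functional $F_\lambda$.
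\end{theorem}

For the proof, let $F\colon\cT\to\cO$ be the universal admissible functional, and put $\sigma=\sigma_F$. Let $A$ be a quotient or an extension of $T(V\oplus M)$, graded by the degree in $M$, whose part of degree zero is $\toba$. We pull $\sigma$ back to $A\#\ku G$, and write $A^\sigma$ for the deformed Hopf algebra over $\cO$. By a \emph{derivation} of $A^\sigma$ we mean an $\cO$-linear functional $D$, supported in degree one in $M$, such that
\[
D(a\cdot_\sigma b)=D(a)\varepsilon(b)+\varepsilon(a)D(b).
\]

\begin{lemma}\label{lem:S2}
Every derivation $D$ of $A^\sigma$ satisfies $D\circ\varsigma=D$ on $A$.
\end{lemma}

\begin{proof}
In this proof $\Ss$ denotes the antipode of the bosonization. The functional $F\circ\Ss^2$ is admissible. It agrees with $F$ on $M'$, because $\varsigma=\theta^{-1}$ there and $F$ is $G$-invariant. So $F\circ\Ss^2=F$. It follows that the functional $Q=F*(F\circ\Ss)$ attached to $\sigma$ satisfies $Q\circ\Ss=Q$. Hence $\Ss_\sigma^2=\Ss^2$. Finally, $D\circ\Ss_\sigma=-D$.
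\end{proof}

\begin{lemma}\label{lem:der}
Every $\lambda\in\Hom_G(M,\ku)$ extends to a derivation of $\toba(V\oplus M)^\sigma$.
\end{lemma}

\begin{proof}
Put $U=V\oplus M$, with $M$ in total degree one. We call an element \emph{linear} if it has degree one in $M$. For $n\ge2$, let $A(n)$ be the quotient of $T(U)$ by $J$ and by the linear relations of $\toba(U)$ of total degree $<n$.

The products $ab$ and $a\cdot_\sigma b$ differ by terms of lower total degree. So the linear part of $A(2)^\sigma$ is the $\cH^\sigma$-bimodule freely generated by $M$ relative to $\ku G$. Hence $\lambda$ extends to a derivation $D$ of $A(2)^\sigma$.

Suppose that $D$ descends to $A(n)^\sigma$. The linear part of the kernel of $A(n)\to A(n+1)$ is generated by the linear elements of $M_n(U)$, for either product. By Theorem \ref{thm:lef} for $U$, these are the elements $\kappa(y)$, where $y$ runs over the linear part $Y$ of $Y_n(U)$.

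Adjoin $Y$ freely to $A(n)$, with the coproduct it has in $T^c(U)$, and call the result $A$. The linear part of $A^\sigma$ is the direct sum of that of $A(n)^\sigma$ and of the bimodule freely generated by $Y$. So $D$ extends to a derivation of $A^\sigma$ with $D(Y)=0$. This derivation is $G$-invariant, so $D\circ\theta=D$. By Lemma \ref{lem:S2} and \eqref{eq:kappa},
\[
0=D(y)=D(\theta\varsigma y)=D(y)+D(\kappa(y)).
\]
Thus $D$ descends to $A(n+1)^\sigma$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Fix $\lambda\in\Hom_G(M,\ku)$, and let $D$ be given by Lemma \ref{lem:der}. By Theorem \ref{thm:pure}, $\Phi$ induces a map of Hopf bimodules over $\cH$
\[
I/I^2\longrightarrow\toba(V\oplus M)\#\ku G .
\]
The deformed actions are defined by the original actions and the coactions of $\cH$, so $\Phi$ respects them as well. Therefore $D'=D\Phi\colon I\to\cO$ equals $\lambda$ on $M'$, and
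\begin{equation}\label{eq:Dprime}
D'(a\cdot_\sigma b)=D'(a)\varepsilon(b)+\varepsilon(a)D'(b)\qquad\text{if }a\in I\text{ or }b\in I .
\end{equation}
Extend $D'$ to $\cT$, invariantly under left and right multiplication by $G$, so that $D'(1)=0$ and $(D'*F)(B')=0$. This is possible by recursion on the degree.

Over the dual numbers $\cO[\eta]$, put $F'=(\varepsilon+\eta D')*F$. Then
\[
\sigma_{F'}=\big(\varepsilon\ot\varepsilon+\eta\,(D'\ot\varepsilon+\varepsilon\ot D'-D'\circ m_\sigma)\big)*\sigma,
\]
where $m_\sigma$ is the deformed product. So $F'$ is admissible by \eqref{eq:Dprime}. It corresponds to a derivation $\partial_\lambda$ of the algebra $\cO$, with $\partial_\lambda\circ F=D'*F$. Modulo the augmentation ideal $\cO^+$, we have $\partial_\lambda F(r)\equiv\lambda(r)$ for $r\in M'$.

Let $t_1,\dots,t_s$ be a homogeneous basis of $M_G$, and let $\partial_1,\dots,\partial_s$ be the derivations attached to the dual basis. The matrix $(\partial_it_j)$ is the identity modulo $\cO^+$, so it is invertible over the completion of $\cO$. Suppose that $P$ is a nonzero homogeneous polynomial of least degree that vanishes in $\cO$. Applying the $\partial_i$, we see that all $\partial P/\partial t_j$ vanish in $\cO$. They are then zero as polynomials. So $P$ is a constant, which is impossible because $\varepsilon$ is admissible.
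\end{proof}

\subsection{Computing the liftings}
For $\lambda\in\Hom_G(M,\ku)$, write $\sigma_\lambda$ and $\alpha_\lambda$ for the maps attached to $F_\lambda$. Define
\begin{equation}\label{eq:L}
\cL(\lambda)=T(V)\#\ku G\,\big/\,\langle\alpha_\lambda(r):r\in M'\rangle .
\end{equation}
Let $r\in M'_n$ have $G$-degree $g$. Then $\alpha_\lambda(r)$ is $r+\lambda(r)(1-g)$ plus terms of degree $<n$, and these terms depend only on the values of $\lambda$ in degrees $<n$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
(a) By induction on the degree, $M'$ generates $I$ for the deformed product too. So $\alpha_\lambda$ induces an isomorphism $\cH^{\sigma_\lambda}\simeq\cL(\lambda)$. The deformation preserves the coalgebra and changes products by terms of lower degree. Hence $\gr\cL(\lambda)\simeq\cH$.

(b) Let $L$ be a lifting. By \cite[Proposition 2.4]{AV} there is a surjective Hopf algebra map $\psi\colon\cT\to L$ that is the identity on $G$, and such that the $(g,1)$-primitive elements of $L$ form $\ku(1-g)\oplus\psi(V_g)$. We choose $\lambda$ degree by degree so that $\psi\alpha_\lambda$ kills $J$.

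Suppose that it kills $J_k$ for $k<n$. As $\psi\alpha_\lambda$ is a Hopf algebra map on $\cT^{\sigma_\lambda}$, it also kills $(VJ+JV)_n$. Moreover it sends each $r\in J_n$ of $G$-degree $g$ to a $(g,1)$-primitive element:
\[
\psi\alpha_\lambda(r)=\nu(r)(1-g)+\psi(\mu(r)).
\]
Here $\mu\colon M_n\to V$ is a morphism in $\ydg$. The functional $\nu$ on $M_n$ is $G$-invariant, once we set it equal to zero in $G$-degree $1$.

We claim that $\mu=0$. We work over $G_V$ and use \eqref{eq:M-sum}. By Lemma \ref{lem:link}, $\mu$ kills the summands $U_a\ot U_b$. Let $L_a\subset L$ be the Hopf subalgebra generated by $G_V$ and $\psi(U_a)$, and filter it by the length of words in $U_a$. The associated graded Hopf algebra is the bosonization of a finite-dimensional pre-Nichols algebra of $U_a$. By Theorem \ref{thm:pre},
\[
\dim L_a=|G_V|\dim\toba(U_a).
\]
So the infinitesimal braiding of $L_a$ is exactly $U_a$. Since $\psi\alpha_\lambda$ maps $T(U_a)$ into $L_a$, we get $\mu(M_n(U_a))\subset U_a$. But $\Hom(M(U_a),U_a)=0$, by Proposition \ref{pro:conn}, Lemma \ref{lem:solv} and $(*)$. This proves the claim.

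Replace $\lambda$ by $\lambda-\nu$, which is allowed by Theorem \ref{thm:smooth}. Then $\psi\alpha_\lambda$ kills $J_k$ for all $k\le n$. As $M$ is finite-dimensional, the process ends with a surjection $\cL(\lambda)\to L$. It is bijective, since the two dimensions agree.

The last assertion of the theorem follows from (b) and Theorem \ref{thm:A}.
\end{proof}

\begin{remark}
By \eqref{eq:twist}, a component $U$ can violate $(*)$ only if $\toba(U)$ has a minimal relation in some degree $n$ with $\theta_U^{\,n-1}=1$. For $\theta_U=-1$ this means a relation of odd degree. Excluding $U\subset M(U)$ for these modules would show that every finite-dimensional pointed Hopf algebra is a cocycle deformation of its associated graded Hopf algebra.
\end{remark}

\begin{thebibliography}{AKM}

\bibitem[AG]{AG} N. Andruskiewitsch, M. Gra\~na, \emph{From racks to pointed Hopf algebras}, Adv. Math. 178 (2003).

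\bibitem[AHV]{AHV} N. Andruskiewitsch, I. Heckenberger, L. Vendramin, \emph{Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups}, arXiv:2411.02304.

\bibitem[AS1]{AS1} N. Andruskiewitsch, H.-J. Schneider, \emph{Finite quantum groups and Cartan matrices}, Adv. Math. 154 (2000).

\bibitem[AS2]{AS2} N. Andruskiewitsch, H.-J. Schneider, \emph{On the classification of finite-dimensional pointed Hopf algebras}, Ann. of Math. 171 (2010).

\bibitem[AV]{AV} N. Andruskiewitsch, C. Vay, \emph{Finite dimensional Hopf algebras over the dual group algebra of the symmetric group in three letters}, Comm. Algebra 39 (2011).

\bibitem[An]{An} I. Angiono, \emph{On Nichols algebras of diagonal type}, J. Reine Angew. Math. 683 (2013).

\bibitem[AnG]{AnG} I. Angiono, A. Garc\'ia Iglesias, \emph{Liftings of Nichols algebras of diagonal type II: all liftings are cocycle deformations}, Selecta Math. 25 (2019).

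\bibitem[AGu]{AGu} I. Angiono, O. S. Guti\'errez, \emph{Pointed Hopf algebras over non-abelian groups with decomposable braidings, II}, arXiv:2612.06253.

\bibitem[AKM]{AKM} I. Angiono, M. Kochetov, M. Mastnak, \emph{On rigidity of Nichols algebras}, J. Pure Appl. Algebra 219 (2015).

\bibitem[ALS]{ALS} I. Angiono, S. Lentner, G. Sanmarco, \emph{Pointed Hopf algebras over non-abelian groups with non-simple standard braidings}, arXiv:2206.10726.

\bibitem[AnS]{AnS} I. Angiono, G. Sanmarco, \emph{Pointed Hopf algebras over non abelian groups with decomposable braidings, I}, arXiv:1905.04285.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Do]{Do} Y. Doi, \emph{Braided bialgebras and quadratic bialgebras}, Comm. Algebra 21 (1993).

\bibitem[GV]{GV} A. Garc\'ia Iglesias, C. Vay, \emph{Finite-dimensional pointed or copointed Hopf algebras over affine racks}, J. Algebra 397 (2014).

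\bibitem[H]{H} I. Heckenberger, \emph{Classification of arithmetic root systems}, Adv. Math. 220 (2009).

\bibitem[HLV]{HLV} I. Heckenberger, A. Lochmann, L. Vendramin, \emph{Braided racks, Hurwitz actions and Nichols algebras with many cubic relations}, Transform. Groups 17 (2012).

\bibitem[HS]{HS} I. Heckenberger, H.-J. Schneider, \emph{Hopf algebras and root systems}, Math. Surveys Monogr. 247, Amer. Math. Soc., 2020.

\bibitem[HV1]{HV1} I. Heckenberger, L. Vendramin, \emph{The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. 19 (2017).

\bibitem[HV2]{HV2} I. Heckenberger, L. Vendramin, \emph{A classification of Nichols algebras of semisimple Yetter--Drinfeld modules over non-abelian groups}, J. Eur. Math. Soc. 19 (2017).

\bibitem[KaS]{KaS} L. Kadison, A. Stolin, \emph{An approach to Hopf algebras via Frobenius coordinates II}, J. Pure Appl. Algebra 176 (2002).

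\bibitem[KS]{KS} M. Kapranov, V. Schechtman, \emph{PROBs and perverse sheaves I. Symmetric products}, arXiv:2102.13321.

\bibitem[Ma]{Ma} A. Masuoka, \emph{Abelian and non-abelian second cohomologies of quantized enveloping algebras}, J. Algebra 320 (2008).

\bibitem[Me]{Me} E. Meir, \emph{Geometric perspective on Nichols algebras}, arXiv:1907.11490.

\bibitem[MS]{MS} A. Milinski, H.-J. Schneider, \emph{Pointed indecomposable Hopf algebras over Coxeter groups}, Contemp. Math. 267 (2000).

\bibitem[Ra]{Ra} Z. Ran, \emph{Deformations of manifolds with torsion or negative canonical bundle}, J. Algebraic Geom. 1 (1992).

\bibitem[Sa]{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[Sp]{Sp} T. A. Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo 31 (1984).

\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983).

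\end{thebibliography}

\end{document}
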